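\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Existence and counting of scattering resonances for bounded potentials with a trace class regularization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A basic question in scattering theory is whether every nonzero real bounded potential of compact support has infinitely many resonances. In odd dimensions $d\ge5$ only one resonance was known to exist in this generality. We study a determinant built from trace class derivatives of the Lippmann--Schwinger operator, and we obtain two main results. First, we answer the question affirmatively for $d=5$ and for every $d\equiv1\pmod 4$, and we show that the counting function satisfies $\limsup n(r)/r>0$. Second, we prove that $n(r)\ge cr/\log r$ for all large $r$, for every such potential if $d=3$ or $5$ and for those in $H^{(d-4)/2}$ in any odd dimension. For $d=7,11,\dots$ our answer is incomplete, but a potential with finitely many resonances must have one exact Sobolev regularity and satisfy an integrality condition.
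\end{abstract}

\section{Introduction}

When a wave meets a localized inhomogeneity, the field left behind by the direct signal consists of damped oscillations. Their complex frequencies, called resonances or scattering poles, depend on the scatterer alone. They describe the decay of quantum states and have long been considered as a means of identifying targets (cf. \cite{cakoni_colton_haddar,dyatlov_zworski,zworski2017}). Such uses presuppose that a scatterer has many resonances, even when its coefficients are rough and change sign. Since resonances are the eigenvalues of a problem that is not self-adjoint, no spectral theorem guarantees this.

We consider the standard model
\begin{equation}\label{schr}
(-\Delta+V-\lambda^2)u=f \text{ in } \R^d,
\end{equation}
where $d\ge3$ is odd and $V\ne0$ is real-valued, bounded and compactly supported. The outgoing solution operator continues meromorphically to $\lambda\in\C$, and its poles are the resonances. The number $n(r)$ of those with $|\lambda|\le r$ is $O(r^d)$ by \cite{zworski1989}, and a matching lower bound is conjectured (cf. \cite{zworski2017}). Growth of the maximal order is known for generic potentials (cf. \cite{christiansen_hislop} and the recent work \cite{cunningham}). The bound $n(r)\ge cr^{d-1}$ is known for potentials of one sign that stay away from zero on a ball (cf. \cite{lax_phillips,vasy}). Complex-valued potentials may have no resonances at all (cf. \cite{christiansen2006}).

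Much less is known for an arbitrary real potential. For smooth $V$, infinitely many resonances were obtained by Melrose \cite{melrose} when $d=3$ and by S\'a Barreto and Zworski \cite{sabarreto_zworski} for all odd $d$. Following work of Christiansen \cite{christiansen1999}, S\'a Barreto \cite{sabarreto} proved for smooth $V$ that
\begin{equation}\label{limsup}
\limsup_{r\to\infty}\frac{n(r)}{r}>0.
\end{equation}
For bounded $V$, Smith and Zworski \cite{smith_zworski} showed that at least one resonance exists, and that infinitely many exist if also $V\in H^{(d-3)/2}(\R^d)$. This settles the case $d=3$. To our knowledge, it has remained open in each odd dimension $d\ge5$ whether every bounded potential has infinitely many resonances.

We settle this problem for $d=5,9,13,\dots$. In these dimensions, and for $d=3$, we prove that every bounded potential satisfies \eqref{limsup}. We also prove that
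\begin{equation}\label{liminf}
n(r)\ge \frac{c\,r}{\log r}\quad\text{for some $c>0$ and all sufficiently large } r.
\end{equation}
This holds for every bounded potential when $d=3$ or $5$, and for every bounded potential in $H^{(d-4)/2}(\R^d)$ in any odd dimension. We know of no earlier rate valid for all large $r$, even for arbitrary smooth potentials in $\R^3$. We do not completely settle the dimensions $d=7,11,\dots$. There we show that a potential with finitely many resonances lies in $H^s$ exactly for $s<(d-4)/2$, and that for any $V$ the real couplings $g$ for which $gV$ has finitely many resonances form a discrete set.

Our trace class regularization is modeled on a step in the existence proof of Cogar \cite{cogar} for modified electromagnetic Stekloff eigenvalues. There an operator is smoothed until it is trace class, and Lidskii's theorem is then combined with a sign condition. We cannot insert a smoothing operator, because this would move the resonances. We differentiate with respect to the frequency instead, which gains one order of smoothing each time and leaves the resonances in place. After $d-3$ derivatives we obtain a trace formula whose leading term has a fixed sign. When $d\equiv1\pmod4$, this is opposite to the sign that finitely many resonances would produce. The idea of recovering the regularity of $V$ from the quadratic term of a trace is due to Smith and Zworski \cite{smith_zworski}, and we use their theorem that one resonance exists. The use of Hadamard's factorization to obtain lower bounds follows \cite{christiansen1999,sabarreto,sabarreto_zworski}.

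The paper is organized as follows. In Section \ref{sec_problem} we define the resonances and prove the smoothing estimate. In Section \ref{sec_det} we construct an auxiliary determinant and derive the trace formula. In Section \ref{sec_properties} we compute its quadratic term, estimate the others, and show that rough potentials have many resonances. We prove the main results in Section \ref{sec_lower}, and in Section \ref{sec_conclusion} we describe what remains open.

\section{The potential scattering problem}\label{sec_problem}

Throughout, $d\ge3$ is odd and $V\in L^\infty(\R^d)$ is real-valued, compactly supported and nonzero. We put
\begin{equation*}
p:=d-3,\qquad \hat V(\xi):=\int e^{-ix\cdot\xi}V(x)\,dx,\qquad \tau(R):=\int_{|\xi|\ge R}|\hat V(\xi)|^2\,d\xi,
\end{equation*}
and we note that $p$ is even. We write $s_\nu(A)$ for the singular values of a compact operator and $\norm{A}_1$ for its trace norm. For trace ideals and the regularized determinants $\det_m$ we refer to \cite{simon}, and for the classical theorems on entire functions we refer to \cite{levin}. Constants may depend on $d$ and $V$.

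We use the variable $\kappa=-i\lambda$. For $\Re\kappa>0$ the operator $R_0(\kappa):=(-\Delta+\kappa^2)^{-1}$ is convolution with
\begin{equation}\label{green}
G_\kappa(x)=|x|^{2-d}q(\kappa|x|)e^{-\kappa|x|},
\end{equation}
where $q$ is a polynomial of degree $p/2$. This kernel is entire in $\kappa$, and
\begin{equation}\label{stone}
G_{-\kappa}(x)-G_\kappa(x)=c_d\,\kappa^{d-2}\int_{\mathbb{S}^{d-1}}e^{\kappa\omega\cdot x}\,d\omega
\end{equation}
for a constant $c_d$ (cf. \cite[Section 3.1]{dyatlov_zworski}). We fix $\chi\in C_c^\infty(\R^d)$ with $\chi V=V$ and define
\begin{equation*}
K(\kappa):=VR_0(\kappa)\chi:L^2(\R^d)\to L^2(\R^d).
\end{equation*}
The solution operator $R_V$ of \eqref{schr} satisfies $R_V\chi=R_0\chi(I+K)^{-1}$ and $(I+K)^{-1}=I-VR_V\chi$. Its poles are therefore the points where $I+K$ fails to be invertible.

\begin{definition}
Let $m:=2d+1$, and let $\{\kappa_i\}$ be the zeros of $\det_m(I+K(\kappa))$, repeated according to their order. The \emph{resonances} are the corresponding values of $\lambda$, and $n(r):=\#\{i \mid |\kappa_i|\le r\}$.
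\end{definition}

This gives the usual multiplicities away from the origin, and the convention at the origin does not affect \eqref{limsup} or \eqref{liminf}. We will use the following result from \cite{smith_zworski}.

\begin{theorem}[Smith--Zworski]\label{theorem:SZ}
In odd dimensions, every nonzero real-valued bounded potential of compact support has at least one resonance.
\end{theorem}

The next lemma shows that differentiation in $\kappa$ acts as a smoothing operator.

\begin{lemma}\label{lemma:smoothing}
For each $j\ge0$ we have
\begin{equation*}
s_\nu\big(K^{(j)}(\kappa)\big)\le C_j(1+|\kappa|)^{j+1}e^{C\max(0,-\Re\kappa)}\,\nu^{-(2+j)/d},\qquad \kappa\in\C,\ \nu\ge1.
\end{equation*}
Moreover, $\norm{K(\kappa)}\le C/|\kappa|$ for $\Re\kappa\ge0$.
\end{lemma}

\begin{proof}
Let $\vartheta\in C_c^\infty(\R)$ equal one near $[0,\operatorname{diam}\operatorname{supp}\chi]$. By the strong Huygens principle,
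\begin{equation*}
\chi R_0(\kappa)\chi=\chi\, b(\kappa,\sqrt{-\Delta})\,\chi,\qquad b(\kappa,\rho):=\int_0^\infty\vartheta(t)e^{-\kappa t}\,\frac{\sin t\rho}{\rho}\,dt.
\end{equation*}
Taking $j$ derivatives in $\kappa$ introduces the factor $(-t)^j$. For $\rho\ge1$ we integrate by parts $j+1$ times, and only the last step produces a boundary term. For $\rho\le1$ we estimate directly. This gives
\begin{equation*}
|\partial_\kappa^jb|\le C_j(1+|\kappa|)^{j+1}e^{C\max(0,-\Re\kappa)}(1+\rho)^{-2-j}.
\end{equation*}
The first claim follows because $s_\nu(\chi(1-\Delta)^{-s/2})\le C_s\nu^{-s/d}$ for $s>0$. The second follows from $\kappa b=\int_0^\infty e^{-\kappa t}\partial_t(\vartheta(t)\rho^{-1}\sin t\rho)\,dt$.
\end{proof}

We fix $r_0\ge1$ such that $\norm{K(\kappa)}\le\frac12$ on $\Pi:=\{\Re\kappa\ge0,\ |\kappa|\ge r_0\}$. No $\kappa_i$ lies in $\Pi$, and hence
\begin{equation}\label{location}
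\Re\kappa_i<r_0,\qquad |\sigma-\kappa_i|\ge c(\sigma+|\kappa_i|)\quad\text{for real }\sigma\ge2r_0.
\end{equation}

\section{The auxiliary determinant}\label{sec_det}

We need an entire function of finite order with the zeros $\kappa_i$. The regularization in $\det_m$ discards terms that can grow exponentially in the left half-plane, so we restore them.

For $k\ge2$, Leibniz' rule and Lemma \ref{lemma:smoothing} show that $\partial_\kappa^p(K^k)$ has singular values $O(\nu^{-(2k+p)/d})$. Since $2k+p>d$, this operator is trace class, and its trace is entire and polynomially bounded for $\Re\kappa\ge0$. We choose entire functions $T_k$ with
\begin{equation*}
T_k^{(p)}=\Tr\,\partial_\kappa^p(K^k),\qquad k\ge2,
\end{equation*}
taking $T_k=\Tr K^k$ whenever $2k>d$. We define the \emph{auxiliary determinant}
\begin{equation*}
D(\kappa):={\det}_m(I+K(\kappa))\exp\left(\sum_{k=2}^{m-1}\frac{(-1)^{k+1}}{k}T_k(\kappa)\right).
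\end{equation*}
On $\Pi$ a logarithm of $D$ is given by
\begin{equation}\label{logD}
\log D=-\frac12T_2+\Theta,\qquad \Theta:=\sum_{k=3}^\infty\frac{(-1)^{k+1}}{k}T_k.
\end{equation}
Since $\norm{K^k}_1\le\norm{K^d}_1\norm{K}^{k-d}$ and $\norm{K^d}_1\le C|\kappa|^d$ on $\Pi$, our choice of $m$ gives
\begin{equation}\label{tail}
\sum_{k\ge m}|T_k(\kappa)|\le \frac{C}{|\kappa|},\qquad\kappa\in\Pi.
\end{equation}

\begin{proposition}\label{prop:order}
The entire function $D$ has finite order.
\end{proposition}

\begin{proof}
By \eqref{logD} and \eqref{tail}, $\log|D|$ is polynomially bounded on $\Pi$. It remains to bound $D(-\kappa)$ for $\kappa\in\Pi$. Put $A:=K(\kappa)$ and $B:=K(-\kappa)$. The kernel of $B-A$ is given by \eqref{stone}. We replace the factor $e^{-\kappa\omega\cdot y}$ in it by its Taylor polynomial in $y$ of degree less than $J$. This yields an operator of rank at most $J^d$, with an error of at most $Ce^{C|\kappa|}(C|\kappa|)^J/J!\le Ce^{C'|\kappa|-J}$. Hence $s_\nu(B-A)\le Ce^{C'|\kappa|-\nu^{1/d}}$, and
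\begin{equation*}
\log\left|\det\big((I+A)^{-1}(I+B)\big)\right|\le\sum_\nu\log\big(1+2s_\nu(B-A)\big)\le C|\kappa|^{d+1}.
\end{equation*}
The identity
\begin{equation*}
\frac{{\det}_m(I+B)}{{\det}_m(I+A)}=\det\big((I+A)^{-1}(I+B)\big)\exp\left(\sum_{k=1}^{m-1}\frac{(-1)^k}{k}\Tr(B^k-A^k)\right)
\end{equation*}
holds for finite rank operators, and it extends to $A$ and $B$ by continuity. By \eqref{stone}, $\Tr(B-A)$ is a multiple of $\kappa^{d-2}$. For $k\ge2$ the entire functions $\Tr(B^k-A^k)$ and $T_k(-\kappa)-T_k(\kappa)$ have the same derivative of order $p$. Thus
\begin{equation*}
D(-\kappa)=e^{P(\kappa)}D(\kappa)\det\big((I+A)^{-1}(I+B)\big)
\end{equation*}
for a polynomial $P$, which gives the required bound.
\end{proof}

Hadamard's factorization theorem now expresses our traces as sums over the resonances. The resulting formula takes the place of Lidskii's theorem.

\begin{corollary}\label{cor:trace}
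Suppose that $n(r)=O(r^b)$ with $b\ge0$, and let $j>b$ be an integer. Then there is a polynomial $P_j$ such that
\begin{equation}\label{trace}
(\log D)^{(j)}(\kappa)=P_j(\kappa)+(-1)^{j-1}(j-1)!\sum_i(\kappa-\kappa_i)^{-j}.
\end{equation}
By \eqref{location}, the sum is $O(\sigma^{b-j})$ as $\kappa=\sigma\to+\infty$.
\end{corollary}

\section{Properties of the auxiliary determinant}\label{sec_properties}

We begin by writing the traces as integrals over closed polygons. For $k\ge2$ let
\begin{equation*}
Y_k:=\{x=(x_1,\dots,x_k)\in(\R^d)^k\mid x_1+\dots+x_k=0\},
\end{equation*}
with the measure $dx=dx_1\cdots dx_{k-1}$. On $Y_k$ we define
\begin{gather*}
\ell(x):=\sum_{l=1}^k|x_l|,\qquad W(x):=\prod_{l=1}^k|x_l|^{2-d},\qquad \Lambda_\kappa(x):=\prod_{l=1}^kG_\kappa(x_l),\\
A_k(x):=\int V(y)V(y+x_1)\cdots V(y+x_1+\dots+x_{k-1})\,dy.
\end{gather*}
Then
\begin{equation}\label{cyclic}
T_k^{(p)}(\kappa)=\int_{Y_k}A_k\,\partial_\kappa^p\Lambda_\kappa\,dx,\qquad\kappa>0.
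\end{equation}
Indeed, $\partial_\kappa^jG_\kappa\in L^t$ whenever $1\le t<\infty$ and $1-1/t<(2+j)/d$. If $j_1+\dots+j_k=p$, we may choose such exponents with $\sum(1-1/t_l)=1$. Young's inequality and the continuity of translations show that $R_0^{(j_1)}V\cdots VR_0^{(j_k)}$ has a bounded continuous kernel. The formula $\Tr B=\lim_{t\to0^+}\Tr(Be^{t\Delta})$ for trace class $B$ then gives \eqref{cyclic}.

From \eqref{green} we have
\begin{equation}\label{Lambda}
|\partial_\kappa^j\Lambda_\kappa|\le C_{j,k}\,W\,\ell^j(1+|\kappa|\ell)^{kp/2}e^{-\ell\Re\kappa}.
\end{equation}
Near a nonzero point of $Y_k$ some $x_l$ does not vanish, and the others may be used as coordinates. Hence $W$ is locally integrable away from the origin, and by homogeneity
\begin{equation}\label{polar}
\int_{Y_k}f(\ell(x))W(x)\,dx=C_k\int_0^\infty f(\ell)\,\ell^{2k-d-1}\,d\ell,\qquad f\ge0.
\end{equation}
We will also use the chain rule for $z=\kappa^2$ in the form
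\begin{equation}\label{chain}
\partial_\kappa^p=\sum_{J=p/2}^pc_J\,\kappa^{2J-p}\,\partial_z^J.
\end{equation}
For $z>0$ the kernels of the powers of $(-\Delta+z)^{-1}$ are positive. It follows that $(-\partial_z)^J\Lambda_\kappa$ is positive and decreasing in $z$. Its integral over $Y_k$ is a multiple of $\int(|\eta|^2+z)^{-k-J}d\eta$, which is finite for $J\ge p/2$.

We first compute the quadratic term. We define a finite positive measure $\mu$ on $(0,\infty)$ by
\begin{equation*}
\int f\,d\mu:=\frac{|\Gamma(2-\frac d2)|\,((p-1)!!)^2}{2(4\pi)^{d/2}(2\pi)^d}\int_{\R^d}\int_0^1f\big(\sqrt{s(1-s)}\,|\xi|\big)\,|\hat V(\xi)|^2\,ds\,d\xi,
\end{equation*}
where $(-1)!!=1$. For $b\ge0$ we have $\int a^b\,d\mu(a)<\infty$ if and only if $V\in H^{b/2}(\R^d)$. We put
\begin{equation*}
\mathcal{I}(\kappa):=\int\frac{a^p}{(\kappa^2+a^2)^{(p+1)/2}}\,d\mu(a),\qquad\Re\kappa>0.
\end{equation*}

\begin{lemma}\label{lemma:quadratic}
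For $\sigma>0$ we have $-\frac12T_2^{(p)}(\sigma)=(-1)^{(d-1)/2}\,\mathcal{I}(\sigma)$ and
\begin{equation}\label{Ibounds}
c\big(\tau(\sigma)-\tau(2\sigma)\big)\le\sigma\,\mathcal{I}(\sigma)\le C.
\end{equation}
\end{lemma}

\begin{proof}
Since $V$ is real, $A_2(x)=(2\pi)^{-d}\int|\hat V(\xi)|^2e^{ix_1\cdot\xi}d\xi$. Let $J\ge p/2$ and write $a^2=s(1-s)|\xi|^2$. By Feynman's formula, the Fourier transform of the integrable function $\partial_z^J(G_\kappa^2)$ is
\begin{align*}
\int\partial_z^J\frac{1}{(|\eta|^2+z)(|\eta+\xi|^2+z)}\,\frac{d\eta}{(2\pi)^d}&=\int_0^1\int\partial_z^J(|\eta|^2+z+a^2)^{-2}\,\frac{d\eta}{(2\pi)^d}\,ds\\
&=\frac{\Gamma(2-\frac d2)}{(4\pi)^{d/2}}\int_0^1\partial_z^J(z+a^2)^{(p-1)/2}\,ds.
\end{align*}
By \eqref{chain} we may replace $\partial_z^J$ with $\partial_\kappa^p$. Comparing binomial series in $a^2/\kappa^2$ gives
\begin{equation}\label{identity}
\partial_\kappa^p(\kappa^2+a^2)^{(p-1)/2}=((p-1)!!)^2\,a^p(\kappa^2+a^2)^{-(p+1)/2}.
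\end{equation}
The sign of $\Gamma(2-\frac d2)$ is $(-1)^{(d-3)/2}$, so the formula follows from \eqref{cyclic}. The upper bound in \eqref{Ibounds} is immediate. For the lower bound we restrict to $\frac14\le s\le\frac34$ and $\sigma\le|\xi|\le2\sigma$.
\end{proof}

To estimate the higher terms we will expand $A_k$ at the origin. The next lemma shows that the Taylor polynomial produces no logarithms.

\begin{lemma}\label{lemma:monomial}
If $Q$ is a homogeneous polynomial of degree $j$ on $Y_k$, then
\begin{equation*}
\int_{Y_k}Q\,\partial_\kappa^p\Lambda_\kappa\,dx=c_Q\,\partial_\kappa^p\big(\kappa^{d-2k-j}\big),\qquad\kappa>0,
\end{equation*}
where the constant $c_Q$ vanishes for odd $j$.
\end{lemma}

\begin{proof}
For odd $j$ we use the symmetry $x\mapsto-x$. For even $j$ put $f(z):=\int Q\,\partial_z^{p/2}\Lambda_\kappa\,dx$. By \eqref{Lambda} and the remarks following \eqref{chain}, this integral converges and may be differentiated under the integral sign. By scaling, $f(z)=f(1)z^{(d-2k-j-p)/2}$. Since $d-2k-j$ is odd, $f=\partial_z^{p/2}(c_Qz^{(d-2k-j)/2})$ for some $c_Q$. The claim follows from \eqref{chain}.
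\end{proof}

We call an exponent $\beta$ \emph{admissible} if $\beta=0$, or if $\beta>0$ is not an integer and $\tau(R)=O(R^{-\beta})$ as $R\to\infty$.

\begin{lemma}\label{lemma:holder}
If $\beta$ is admissible, then $A_k=Q_k+B_k$, where $Q_k$ is a polynomial and $|B_k|\le C_k\ell^\beta$ on $Y_k$.
\end{lemma}

\begin{proof}
For $\beta=0$ we take $Q_k=0$. For $\beta>0$ it suffices by Taylor's theorem to show that $A_k$ lies in the H\"older space $C^\beta(Y_k)$. Let $\zeta\in C_c^\infty(\{|\xi|<2\})$ equal one for $|\xi|\le1$, and define $V_j$ by $\hat V_j=\zeta(2^{-j}\cdot)\hat V$. These functions are uniformly bounded and tend to $V$ in $L^2$. If $A_{k,j}$ denotes $A_k$ with $V_j$ in place of $V$, then $A_{k,j}\to A_k$ uniformly, and $A_{k,0}$ has bounded derivatives of all orders.

The difference $A_{k,j+1}-A_{k,j}$ is a sum of $k$ integrals. In each, one factor is a translate of $V_{j+1}-V_j$, whose Fourier transform is supported in $|\xi|\ge2^j$. The others are translates of $V_j$ or $V_{j+1}$. Fix an integer $h$ with $2^h>2k$. If these other factors are replaced with translates of $V_{j-h}$, the integral vanishes, because their product has Fourier transform supported in $|\xi|<2^j$. Replacing them one at a time, we find
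\begin{equation*}
\norm{A_{k,j+1}-A_{k,j}}_{L^\infty}\le C\norm{V_{j+1}-V_j}_{L^2}\max_{l=j,j+1}\norm{V_l-V_{j-h}}_{L^2}\le C\tau(2^{j-h}).
\end{equation*}
This difference has Fourier transform supported in a ball of radius $C2^j$. By Bernstein's inequality its derivatives of order $l$ are $O(2^{j(l-\beta)})$. Since $\beta$ is not an integer, summation over $j\ge0$ gives $A_k\in C^\beta$.
\end{proof}

For $0<\theta<1$ we define the region
\begin{equation*}
\Omega_\theta:=\{\kappa\in\C\mid\Re\kappa\ge r_0+|\Im\kappa|^\theta\}\subset\Pi.
\end{equation*}

\begin{proposition}\label{prop:higher}
If $\beta$ is admissible, then
\begin{equation}\label{Theta}
\Theta^{(p)}(\sigma)=O(\sigma^{-3-\beta}+\sigma^{-1-p})\quad\text{as }\sigma\to+\infty.
\end{equation}
If also $\beta>d-6$, then there are a polynomial $P$ and a number $\theta\in(0,1)$ such that $\Theta_0:=\Theta-P$ is bounded on $\Omega_\theta$.
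\end{proposition}

\begin{proof}
The terms with $k\ge m$ are covered by \eqref{tail} and Cauchy's estimates. For $3\le k<m$ we insert $A_k=Q_k+B_k$ into \eqref{cyclic}. By Lemma \ref{lemma:monomial} the contribution of $Q_k$ is $L_k^{(p)}$, where $L_k$ is a Laurent polynomial whose exponents are at most $d-6<p$. Thus $L_k^{(p)}(\sigma)=O(\sigma^{-1-p})$. By \eqref{Lambda} and \eqref{polar}, the contribution of $B_k$ is at most
\begin{equation*}
C\int_0^\infty\ell^{\beta+2k-4}(1+\sigma\ell)^{kp/2}e^{-\sigma\ell}\,d\ell=C'\sigma^{3-2k-\beta}.
\end{equation*}
This proves \eqref{Theta}.

Now suppose that $\varepsilon:=\beta+6-d>0$. The same estimates show that $\int B_k\Lambda_\kappa\,dx$ converges, is holomorphic for $\Re\kappa>0$, and satisfies
\begin{equation*}
\left|\int_{Y_k}B_k\Lambda_\kappa\,dx\right|\le C(\Re\kappa)^{-\varepsilon}\left(\frac{|\kappa|}{\Re\kappa}\right)^{mp/2},\qquad\Re\kappa\ge1.
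\end{equation*}
On $\Omega_\theta$ we have $|\kappa|\le2(\Re\kappa)^{1/\theta}$, so this is bounded if $\theta$ is close to one. The function $T_k-L_k-\int B_k\Lambda_\kappa\,dx$ has vanishing derivative of order $p$ and is therefore a polynomial. Since the negative powers in $L_k$ are bounded on $\Omega_\theta$, the second claim follows.
\end{proof}

The higher terms gain two powers of $\sigma$ over the quadratic term. Together with the trace formula, this shows that a potential with few resonances cannot be rough.

\begin{theorem}\label{theorem:regularity}
Let $d\ge5$ and $0\le b<d-4$. If $n(r)=O(r^b)$, then
\begin{equation}\label{main_identity}
(-1)^{(d-1)/2}\,\mathcal{I}(\sigma)+\Theta^{(p)}(\sigma)=-(p-1)!\sum_i(\sigma-\kappa_i)^{-p},\qquad\sigma>r_0,
\end{equation}
and $\tau(R)=O(R^{-(d-4-b)})$. In particular, $V\in H^s(\R^d)$ for all $s<(d-4-b)/2$.
\end{theorem}

\begin{proof}
We apply \eqref{trace} with $j=p$. By \eqref{logD} and Lemma \ref{lemma:quadratic}, its left-hand side is that of \eqref{main_identity}. This tends to zero as $\sigma\to\infty$, by \eqref{Ibounds} and by \eqref{Theta} with $\beta=0$. Hence $P_p=0$, which proves \eqref{main_identity}.

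If $\beta$ is admissible, then \eqref{main_identity} and \eqref{Theta} give $\mathcal{I}(\sigma)=O(\sigma^{b-p}+\sigma^{-3-\beta})$. Summing \eqref{Ibounds} over dyadic values of $\sigma$, we obtain
\begin{equation*}
\tau(R)=O(R^{-\beta'}),\qquad\beta':=\min(d-4-b,\ \beta+2).
\end{equation*}
If $\beta'<d-4-b$, then every non-integer in $(\beta+1,\beta+2)$ is admissible. Starting from $\beta=0$, we reach $\beta'=d-4-b$ in finitely many steps.
\end{proof}

\section{Lower bounds for the number of resonances}\label{sec_lower}

We first prove \eqref{limsup} and \eqref{liminf} under a regularity assumption that is vacuous for $d=3$ and $d=5$. We then remove this assumption from \eqref{limsup} for all $d\equiv1\pmod4$, and we finish with the other dimensions.

\subsection{Bounds for all large radii}

We will show that $D$, after multiplication by the exponential of a polynomial, is bounded on some $\Omega_\theta$. The next two lemmas turn such a bound into a lower bound for the number of zeros. We write $M(r):=\max_{|\kappa|\le r}|E(\kappa)|$.

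\begin{lemma}\label{lemma:PL}
If a nonconstant entire function $E$ is bounded on $\Omega_\theta$, then $\log M(r)\ge c_0r$ for some $c_0>0$ and all large $r$.
\end{lemma}

\begin{proof}
We may assume that $|E|\le1$ on $\Omega_\theta$. Put $U:=\C\setminus\Omega_\theta$ and $\zeta:=B-\kappa$, so that $\Re\zeta\ge B-r_0-|\Im\zeta|^\theta$ on $\overline U$. If $B$ is large, then on $\overline U$ we have $\zeta\ne0$ and $\theta|\arg\zeta|\le\theta_1$ for some $\theta_1<\pi/2$. Hence $\psi:=\zeta+2\zeta^\theta/\cos\theta_1$ has positive real part on $\overline U$. The function
\begin{equation*}
\omega_r:=\frac2\pi\arg\frac{r/2+i\psi}{r/2-i\psi}\in(0,2)
\end{equation*}
is harmonic there. For large $r$ it is at least one on $\overline U\cap\{|\kappa|=r\}$, where $|\psi|\ge r/2$. The maximum principle gives $\log|E|\le\omega_r\log M(r)$ on $U\cap\{|\kappa|<r\}$. At a fixed point we have $\omega_r=O(1/r)$. If $\liminf r^{-1}\log M(r)=0$, it follows that $|E|\le1$ on $\C$, contrary to Liouville's theorem.
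\end{proof}

\begin{lemma}\label{lemma:zeros}
Let $E=De^{-P}$ for a polynomial $P$. Suppose that $\log E=F+\Theta_0$ on $\Omega_\theta$, where $\Theta_0$ is bounded and $F$ is holomorphic for $\Re\kappa>0$. If $\Re F\le0$ in this half-plane and $F(\sigma)=o(\sigma)$ as $\sigma\to+\infty$, then \eqref{limsup} and \eqref{liminf} hold.
\end{lemma}

\begin{proof}
The function $E$ has finite order and is bounded on $\Omega_\theta$. It is nonconstant by Theorem \ref{theorem:SZ}. For large $r$ and $R\ge2r$ we put
\begin{equation*}
E_R(\kappa):=E(\kappa)\prod_{|\kappa_i|\le R}(\kappa-\kappa_i)^{-1},\qquad g:=\frac{E_R'}{E_R}=\frac{E'}{E}-\sum_{|\kappa_i|\le R}\frac1{\kappa-\kappa_i}.
\end{equation*}
Then $g$ is holomorphic for $|\kappa|\le R$. By \eqref{location} we have $|r-\kappa_i|\ge r/2$, so $|\kappa-\kappa_i|\le5|r-\kappa_i|$ for $|\kappa|\le r$. Comparing $E(\kappa)$ with $E(r)$ and using Lemma \ref{lemma:PL}, we obtain
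\begin{equation}\label{compare}
c_0r\le\log M(r)\le C+n(R)\log5+2r\max_{|\kappa|\le r}|g(\kappa)|.
\end{equation}

Next let $\kappa=r+iy$ with $|y|\le r\log r$. The Schwarz--Pick and Harnack inequalities for the half-plane give
\begin{equation*}
|F'(\kappa)|\le\frac{-\Re F(\kappa)}{r}\le\frac{4|\kappa|^2}{r^2}\,\frac{|F(r)|}{r}.
\end{equation*}
For large $r$ the disc of radius $r/2$ about $\kappa$ lies in $\Omega_\theta$, so $\Theta_0'(\kappa)=O(1/r)$. Therefore
\begin{equation}\label{line}
|g(\kappa)|\le\left(o(1)+\frac{2n(R)}{r}\right)\frac{|\kappa|^2}{r^2},\qquad\kappa=r+iy,\ |y|\le r\log r,
\end{equation}
where $o(1)$ depends only on $r$. We have also shown that $E'(r)/E(r)\to0$.

Suppose that \eqref{limsup} fails, so that $n(r)=o(r)$. By \eqref{trace} we have $(E'/E)'=\tilde P-\sum(\kappa-\kappa_i)^{-2}$ for a polynomial $\tilde P$, and the sum is $o(1/\sigma)$ on the positive axis. Since $E'(r)/E(r)\to0$, we must have $\tilde P=0$. We take $R=2r$. For $|\kappa|\le r$ we obtain
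\begin{equation*}
|g'(\kappa)|\le4\sum_{|\kappa_i|>2r}|\kappa_i|^{-2}=o(1/r).
\end{equation*}
Since $g(r)=o(1)$ by \eqref{line}, the right-hand side of \eqref{compare} is $o(r)$. This contradiction proves \eqref{limsup}.

Suppose now that \eqref{liminf} fails. With $R=r\log r$, we then have $n(R)=o(r)$ along a sequence $r\to\infty$. For $|\kappa|=3R$ and $|\kappa_i|\le R$ we have $|\kappa-\kappa_i|\ge|r_0-\kappa_i|$. Hence $|E_R(\kappa)/E_R(r_0)|\le M(3R)/|E(r_0)|$ for $|\kappa|\le3R$. Since $E$ has finite order and $E_R$ has no zeros in $|\kappa|\le R$, the Borel--Carath\'eodory and Cauchy inequalities give $|g|\le R^C$ for $|\kappa|\le R/2$.

We consider $\tilde g(\kappa):=r^2g(\kappa)/(\kappa-2r)^2$ on the half-disc
\begin{equation*}
\{\kappa\mid|\kappa-r|\le R/4,\ \Re\kappa\le r\}.
\end{equation*}
On the diameter we have $|\kappa-2r|=|\kappa|$, so \eqref{line} gives $|\tilde g|\le\eta$ with $\eta\to0$ along our sequence. On the arc we have $|\tilde g|\le R^C$. At points with $|\kappa|\le r$, the harmonic measure of the arc is at most $Cr/R=C/\log r$. The two-constants theorem yields
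\begin{equation*}
\max_{|\kappa|\le r}|g|\le9\max_{|\kappa|\le r}|\tilde g|\le9\eta^{1/2}R^{C'/\log r}\to0.
\end{equation*}
This again contradicts \eqref{compare}.
\end{proof}

To construct $F$ we must integrate $\mathcal{I}$ a total of $p$ times while keeping a sign. For $\Re w>0$ we define
\begin{equation*}
\varphi(w):=\gamma\int_0^1(1-t^2)^{(p-1)/2}\frac{w}{w^2+t^2}\,dt,\qquad\gamma:=\frac{2}{\pi((p-1)!!)^2}.
\end{equation*}

\begin{lemma}\label{lemma:phi}
We have $\varphi^{(p)}(w)=(1+w^2)^{-(p+1)/2}$ and $\Re\varphi\ge0$. If $d\ge5$, then $\varphi$ extends holomorphically to a neighborhood of zero, and
\begin{equation*}
\Re\varphi(w)\le\varphi(0),\qquad|\varphi(w)-\varphi(0)|\le C\min(1,|w|),\qquad\Re w>0.
\end{equation*}
In this case, for $0\le j\le p$ the function $(-1)^j\varphi^{(j)}$ is positive on $[0,\infty)$ and tends to zero at infinity.
\end{lemma}

\begin{proof}
We have $\int_0^1(1-t^2)^{-1/2}w(w^2+t^2)^{-1}dt=\frac\pi2(1+w^2)^{-1/2}$, and the polynomial $(1-t^2)^{p/2}-(1+w^2)^{p/2}$ is divisible by $w^2+t^2$. Hence
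\begin{equation*}
\varphi(w)=\frac{\pi\gamma}{2}(1+w^2)^{(p-1)/2}+Q(w),
\end{equation*}
where $Q$ is an odd polynomial of degree less than $p$. The formula for $\varphi^{(p)}$ follows from \eqref{identity}. We also have
\begin{equation*}
\Re\varphi(w)=\frac\gamma2\int_{-1}^1(1-t^2)^{(p-1)/2}\,\Re\frac1{w-it}\,dt.
\end{equation*}
This Poisson integral is nonnegative, and for $p\ge2$ it is at most $\pi\gamma/2=\varphi(0)$. The bound on $|\varphi(w)-\varphi(0)|$ follows from the closed form for $|w|\le2$ and from the definition for $|w|\ge2$. The definition also shows that $\varphi$ and all its derivatives vanish at $+\infty$. The signs are obtained by integrating $\varphi^{(p)}>0$ from infinity.
\end{proof}

We define the exponent
\begin{equation*}
s(d):=\begin{cases}0,&d=3,\\ (d-5)/2,&d=5,9,13,\dots,\\ (d-4)/2,&d=7,11,15,\dots.\end{cases}
\end{equation*}

\begin{theorem}\label{theorem:all_r}
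If $V\in H^{s(d)}(\R^d)$, then \eqref{limsup} and \eqref{liminf} hold. In particular, both hold for every nonzero real bounded potential of compact support in $\R^3$ or $\R^5$.
\end{theorem}

\begin{proof}
The exponent $\beta=\max(0,d-\frac{11}2)$ is admissible and exceeds $d-6$. By Proposition \ref{prop:higher}, $\Theta$ is the sum of a polynomial and a function $\Theta_0$ that is bounded on some $\Omega_\theta$. We define
\begin{equation*}
F(\kappa):=\begin{cases}\displaystyle\int a^{p-1}\big(\varphi(\kappa/a)-\varphi(0)\big)\,d\mu(a),&d\equiv1\pmod4,\\[2ex] \displaystyle-\int a^{p-1}\varphi(\kappa/a)\,d\mu(a),&d\equiv3\pmod4.\end{cases}
\end{equation*}
If $d\equiv1\pmod4$, the integrand is bounded by $Ca^{d-5}\min(a,|\kappa|)$, and $\int a^{d-5}d\mu<\infty$. If $d=7,11,\dots$, it is bounded by $Ca^{d-4}$, and $\int a^{d-4}d\mu<\infty$. If $d=3$, it equals $(\kappa^2+a^2)^{-1/2}$ and is bounded by $1/\Re\kappa$. In each case $F$ is holomorphic for $\Re\kappa>0$, and $F(\sigma)=o(\sigma)$ by dominated convergence.

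Lemma \ref{lemma:phi} gives $\Re F\le0$ and $F^{(p)}=(-1)^{(d-1)/2}\mathcal{I}$. By Lemma \ref{lemma:quadratic}, $F$ differs from $-\frac12T_2$ by a polynomial. In view of \eqref{logD}, Lemma \ref{lemma:zeros} applies.
\end{proof}

\subsection{The dimensions $d\equiv1\pmod4$}

If $n(r)=o(r)$, then Theorem \ref{theorem:regularity} places $V$ in $H^s$ for every $s<s(d)$. A second use of the sign of the quadratic term gives the endpoint, and with it our main result.

\begin{theorem}\label{theorem:main}
Let $d\ge5$ and $d\equiv1\pmod4$. Then every nonzero real bounded potential of compact support in $\R^d$ has infinitely many resonances, and \eqref{limsup} holds.
\end{theorem}

\begin{proof}
By Theorem \ref{theorem:all_r} we may assume that $d\ge9$. Suppose that $n(r)=o(r)$. Theorem \ref{theorem:regularity} with $b=1$ gives $\tau(R)=O(R^{-(d-5)})$. Hence $\int a^{p-3}d\mu<\infty$, and $\beta=d-\frac{11}2$ is admissible. The function $\Theta_0$ of Proposition \ref{prop:higher} satisfies $\Theta_0''(\sigma)=O(\sigma^{-2})$ by Cauchy's estimates. By Lemma \ref{lemma:phi} the function
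\begin{equation*}
f(\sigma):=\int a^{p-3}\varphi''(\sigma/a)\,d\mu(a)
\end{equation*}
is positive, tends to zero at infinity, and satisfies $f^{(p-2)}=\mathcal{I}$. Since $d\equiv1\pmod4$, it differs from $-\frac12T_2''$ by a polynomial. Thus \eqref{trace} with $j=2$ gives
\begin{equation*}
f(\sigma)+\Theta_0''(\sigma)=-\sum_i(\sigma-\kappa_i)^{-2},
\end{equation*}
where no polynomial appears because all three terms tend to zero. Integrating from $\sigma_0:=2r_0$ to $\sigma$ and taking real parts, we obtain
\begin{equation*}
\int_{\sigma_0}^\sigma f(t)\,dt\le C+\sum_i\Re\left(\frac1{\sigma-\kappa_i}-\frac1{\sigma_0-\kappa_i}\right).
\end{equation*}
By \eqref{location} we have $\Re\frac{1}{\sigma_0-\kappa_i}>0$, so the terms with $|\kappa_i|\le\sigma$ contribute at most $2n(\sigma)/\sigma$. The other terms contribute at most $C\sigma\sum_{|\kappa_i|>\sigma}|\kappa_i|^{-2}$. Both quantities are bounded as $\sigma\to\infty$. Tonelli's theorem therefore yields
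\begin{equation*}
\int a^{p-2}|\varphi'(\sigma_0/a)|\,d\mu(a)=\int_{\sigma_0}^\infty f(t)\,dt<\infty.
\end{equation*}
Since $|\varphi'|$ has a positive lower bound on $[0,1]$, we conclude that $\int a^{d-5}d\mu<\infty$. This means that $V\in H^{s(d)}(\R^d)$, and Theorem \ref{theorem:all_r} contradicts $n(r)=o(r)$.
\end{proof}

\subsection{The dimensions $d\equiv3\pmod4$}

In these dimensions the leading terms on the two sides of \eqref{main_identity} have the same sign when there are finitely many resonances. We then obtain a formula for their number.

\begin{theorem}\label{theorem:other}
Let $d\ge7$ and $d\equiv3\pmod4$. If the total number $N$ of resonances is finite, then $V\in H^s(\R^d)$ if and only if $s<(d-4)/2$, and
\begin{equation}\label{integer}
\lim_{\sigma\to\infty}\frac{\sigma^{d-3}\,\mathcal{I}(\sigma)}{(d-4)!}=N\ge1.
\end{equation}
\end{theorem}

\begin{proof}
Theorem \ref{theorem:regularity} with $b=0$ gives $\tau(R)=O(R^{-(d-4)})$, and Theorem \ref{theorem:all_r} shows that $V\notin H^{(d-4)/2}(\R^d)$. The exponent $\beta=d-\frac92$ is admissible, so $\Theta^{(p)}(\sigma)=O(\sigma^{-1-p})$ by \eqref{Theta}. We multiply \eqref{main_identity} by $\sigma^p$ and let $\sigma\to\infty$. Finally, $N\ge1$ by Theorem \ref{theorem:SZ}.
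\end{proof}

Replacing $V$ with $gV$ multiplies $\mathcal{I}$ by $g^2$. If $gV$ has finitely many resonances for one real $g\neq0$, then the limit in \eqref{integer} exists for $V$ and equals some $L>0$. Every such $g$ then satisfies $g^2L\in\mathbb{N}$. Together with Theorems \ref{theorem:all_r} and \ref{theorem:main}, this gives the following result.

\begin{corollary}
In every odd dimension $d\ge3$, each bounded interval contains at most finitely many real $g$ for which $gV$ has only finitely many resonances.
\end{corollary}

\section{Conclusion}\label{sec_conclusion}

By differentiating the powers of $VR_0$ until they are trace class and examining the sign of the quadratic term, we have proved that every nonzero real bounded potential of compact support has infinitely many resonances in dimensions $d=5,9,13,\dots$. In these dimensions and in dimension three, the bound \eqref{limsup} needs no smoothness. We have also obtained the bound \eqref{liminf} for all large radii, without further assumptions when $d=3$ or $5$.

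For $d=7,11,\dots$ we have not excluded potentials that satisfy \eqref{integer}. In $\R^7$ the critical regularity is that of a continuous potential whose gradient jumps across a smooth hypersurface. The sign of the quadratic term gives no obstruction in this case, and we expect that information on the growth of $D$ in the left half-plane will be needed. The conjectured bound $n(r)\ge cr^d$ also remains beyond the reach of our method.

\end{document}
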